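\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}^*}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ot}{\otimes}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}

\title{\bf A multipartite Thoma theorem}
\author{Claude}
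\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Thoma's theorem lists the extremal characters of the infinite symmetric group $S_\infty$, or equivalently the spherical functions of $S_\infty\times S_\infty$ relative to its diagonal. For $D\geq3$ factors, spherical functions are positive definite multiplicative functions of $D$-colored graphs. The trace-invariants of $D$-partite pure states provide examples, as observed by Neretin, but no classification was available. We give one for every $D$. A spherical function is specified by a $\mathbb Z_2$-graded Hilbert space $H_B$ for each non-empty set $B$ of parties, together with an even unit vector in $\bigoplus_{\cP}\bigotimes_{B\in\cP}H_B$, where $\cP$ runs over the set partitions of the parties. Once redundant subspaces are removed, these data are unique up to a unitary on each $H_B$. The proof has parallels with the method of mirror doubling, dipole equations and integrality by which Carrozza, Chevrier and Lionni characterized hypergraph-tensor states. We deduce a description of all limits of multipartite pure states of growing dimension. We also determine the limiting row and column frequencies of Young diagrams with a non-zero Kronecker coefficient, with no bound on the number of rows.
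\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The local unitary orbit of a pure state $\psi$ of $D$ parties is determined by its \emph{trace-invariants}, the polynomials obtained by contracting copies of $\psi$ and $\bar\psi$ along a $D$-colored graph (see \cite{CCL1,CCL} and references therein). These invariants can be collected in a single function. If $g=(g_1,\dots,g_D)$ is a tuple of permutations, and $g_c$ permutes the $n$ copies of party $c$, we set
\begin{equation}\label{eq:trace}
 \Tr_g(\psi)=\ip{\psi^{\ot n}}{g\,\psi^{\ot n}}\,.
\end{equation}
As a function on the group $\G=S_\infty^D$, this is positive definite, invariant on both sides under the diagonal subgroup $\K$, and multiplicative over the connected components of the graph. The normalized functions with these three properties are the \emph{spherical functions} of the pair $(\G,\K)$. They label the irreducible unitary representations of $\G$ with a $\K$-fixed vector. The problem addressed here is to find all of them.

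For $D=2$, this is the problem of finding the extremal characters of $S_\infty$, which Thoma solved in 1964 \cite{Thoma}. Such a character $\chi_{\alpha,\beta}$ is multiplicative over cycles, and its value on a cycle of length $k\geq2$ is
\begin{equation}\label{eq:thoma}
 \sum_i\alpha_i^k+(-1)^{k-1}\sum_j\beta_j^k\,,\qquad \alpha_1\geq\alpha_2\geq\dots\geq0\,,\quad\beta_1\geq\beta_2\geq\dots\geq0\,,\quad\sum_i\alpha_i+\sum_j\beta_j\leq1\,.
\end{equation}
One recognizes the power sums of an entanglement spectrum with a bosonic part $\alpha$, a fermionic part $\beta$, and possibly some missing mass. Other proofs were given by Vershik and Kerov \cite{VK}, and by Okounkov \cite{Ok} within Olshanski's theory of $(G,K)$-pairs \cite{Ol}.

The pair with $D=3$, the \emph{infinite tri-symmetric group}, was studied by Neretin \cite{Ner,NerSurvey}, and general $D$ by Gaifullin and Neretin \cite{GN}. These works identify the double cosets with colored triangulations. Neretin constructed spherical functions from unit vectors in tensor products of ordinary or graded Hilbert spaces, which are the functions \eqref{eq:trace} and their fermionic variants. To our knowledge, the list of all spherical functions has remained unknown for every $D\geq3$. Two features of the bipartite case are lost: a tensor has no singular value decomposition, and the finite pairs $(S_n^D,S_n)$ are no longer Gelfand pairs in general. Related results exist for edge-coloring models of graphs. Szegedy \cite{Sz} and Schrijver \cite{Sch} characterized the partition functions of finite-dimensional models, and Regts and Schrijver \cite{RS} constructed limits of such models evaluated on simple graphs. In our problem no dimension is given, and multiple edges carry an essential part of the answer.

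\medskip

Our strategy has parallels in the recent paper of Carrozza, Chevrier and Lionni \cite{CCL}. There, a Cauchy--Schwarz inequality compares a graph with its mirror doubles, and an \emph{entanglement spread} measures the defect. When suitable spreads vanish, the state obeys graphical equations which allow one to remove dipoles. A moment argument then forces certain parameters to be integers, and the state is identified as a product of GHZ states shared by subsets of the parties, called a \emph{hypergraph-tensor state}.

We work without being given a state, and without assuming that any spread vanishes. The insertion of a dipole defines a self-adjoint operator in the representation attached to a spherical function. On an eigenspace with non-zero eigenvalue, the dipole can be removed at the cost of a constant, as in \cite{CCL}. On the kernel, certain mirror doubles vanish, and this yields a second family of graphical equations. These equations show that any mass missing from the one-party spectra is carried by subsets of parties which move together. Such a subset behaves like a GHZ state of infinite dimension.

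Two ingredients are borrowed. Weak limits of transpositions, and the antisymmetrization argument for integrality, are taken from the work of Olshanski and Okounkov on $D=2$ \cite{Ol,Ok}. The last step of the existence proof uses the quantum de Finetti theorem \cite{HM}.

\paragraph{Main results and plan of the paper.} In {\bf Sec.~\ref{sec:gen}} we introduce \emph{block states} and state the classification (Thm.~\ref{thm:main}): spherical functions are in bijection with minimal block states up to local unitaries. The cases $D=2,3,4$ are illustrated there.

{\bf Sec.~\ref{sec:dip}} is the core of the proof. We define the dipole operators, derive their graphical equations (Lems.~\ref{lem:mirror} and \ref{lem:second}), and use them to split each vertex into blocks of parties (Prop.~\ref{prop:blocks}). We then show that the blocks come in countably many types, each bosonic or fermionic and of finite multiplicity (Prop.~\ref{prop:int} and Cor.~\ref{cor:types}).

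In {\bf Sec.~\ref{sec:class}} we reconstruct the block state and prove that it is unique.

{\bf Sec.~\ref{sec:app}} contains two applications. Cor.~\ref{cor:limits} shows that Neretin's examples are dense, and identifies all limits of ordinary multipartite states. Cor.~\ref{cor:kron} extends to arbitrary Young diagrams the correspondence between Kronecker coefficients and marginal spectra, which was established for a bounded number of rows in \cite{CM,Kl,CHM}.

\section{Generalities about spherical functions and block states}\label{sec:gen}

\subsection{Background and notations}

We fix $D\geq2$ and write $[n]=\{1,\dots,n\}$. Hilbert spaces are separable, and inner products are linear in the second argument.

\paragraph{Legs, replicas and blocks.} Let $S_\infty$ be the group of finitely supported permutations of $\N=\{1,2,\dots\}$. We set $\G=S_\infty^D$ and $\G_n=S_n^D$, and let $\K$ be the diagonal subgroup of $\G$. A \emph{leg} is a pair $(c,i)\in[D]\times\N$, and $c$ is its \emph{color}. The group $\G$ acts on legs by $g(c,i)=(c,g_c(i))$. For $B\subset[D]$ we write $B_i=B\times\{i\}$, and we call $[D]_i$ the \emph{replica} $i$. The \emph{support} of $g$ is the set of $i$ moved by some $g_c$.

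A \emph{block} is a non-empty set $b$ of legs of pairwise distinct colors, which need not lie in the same replica. Its set of colors is $\col(b)$. Any two blocks with the same colors are related by an element of $\G$.

To $g\in\G_n$ corresponds the $D$-colored graph in which an edge of color $c$ joins the white vertex $i$ to the black vertex $g_c(i)$. The double cosets of $\K$ are the isomorphism classes of such graphs, up to components with two vertices.

\paragraph{Spherical functions.} Let $\cS_D$ be the convex set of positive definite $\K$-bi-invariant functions $f:\G\to\C$ with $f(1)=1$. Its extreme points are called \emph{spherical functions}. We say that $f$ is \emph{multiplicative} if $f(gh)=f(g)f(h)$ whenever $g$ and $h$ have disjoint supports. The following lemma is standard (cf.~\cite{Ol,Ner}). A proof is included in App.~\ref{app}.

\begin{lem}\label{lem:mult}
A function in $\cS_D$ is spherical if and only if it is multiplicative. Every $f\in\cS_D$ is an average $\int f'\,d\mu(f')$ of spherical functions. If $f$ is multiplicative, then in any such average $f'=f$ almost surely.
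\end{lem}

\paragraph{Results used from the literature.} The classification relies on two classical theorems.
\begin{itemize}
\item \emph{Schur--Weyl duality.} The irreducible representations of $S_r$ which occur in $(\C^m)^{\ot r}$ are exactly those whose Young diagram has at most $m$ rows. The commutant of $U(m)$ on this space is spanned by $S_r$.
\item \emph{The bosonic de Finetti theorem} (\cite{HM}; see also \cite{LNR}). Let $E$ be a Hilbert space. For each $k\geq1$, let $\Gamma^{(k)}$ be a density operator on $\Sym^k(E)$, equal to the partial trace of $\Gamma^{(k+1)}$. Then there is a probability measure $\mu$ on the unit sphere of $E$ such that $\Gamma^{(k)}=\int|\psi^{\ot k}\rangle\langle\psi^{\ot k}|\,d\mu(\psi)$ for all $k$.
\end{itemize}

\subsection{Block states and statement of the classification}

A \emph{graded} Hilbert space is an orthogonal sum of an even and an odd subspace. We denote by $\Theta$ the operator equal to $+1$ on the first and $-1$ on the second. In tensor products, different orderings of the factors are identified by the usual sign rule: exchanging two adjacent odd vectors produces a factor $-1$.

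Suppose we are given a graded Hilbert space $H_B$, possibly zero, for each non-empty $B\subset[D]$. For a finite set of legs $L$, we define
\begin{equation}
 \F(L)=\bigoplus_{\cP}\ \bigotimes_{b\in\cP}H_{\col(b)}\,,
\end{equation}
where $\cP$ runs over the partitions of $L$ into blocks, and $\F(\emptyset)=\C$. An element $g\in\G$ defines a unitary $\F(L)\to\F(gL)$, which carries the factor attached to $b$ to the factor attached to $gb$. For disjoint $L$ and $L'$, we have an inclusion $\F(L)\ot\F(L')\subset\F(L\sqcup L')$. We set
\[
 \F_n=\F([D]\times[n])\,,\qquad V_B=\F(B_1)\,,\qquad V=V_{[D]}\,.
\]
Thus $\F_n$ is a unitary representation of $\G_n$, and it contains $V^{\ot n}$.

\begin{defi}
A \emph{block state} is a family $(H_B)$ together with an even unit vector
\[
 \psi\in V=\bigoplus_{\cP\text{ partition of }[D]}\ \bigotimes_{B\in\cP}H_B\,.
\]
We associate with it the function
\begin{equation}\label{eq:fpsi}
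 f_\psi(g)=\ip{\psi^{\ot n}}{g\,\psi^{\ot n}}_{\F_n}\,,\qquad g\in\G_n\,.
\end{equation}
We denote by $\rho_B$ the reduced density operator on $V_B$ of the component of $\psi$ in $V_B\ot V_{B^c}$, and by $h_B$ the compression of $\rho_B$ to $H_B\subset V_B$. The block state is \emph{minimal} if every $h_B$ is injective.
\end{defi}

The operators $\rho_B$ and $h_B$ are positive, have trace at most $1$, and commute with $\Theta$. Replacing each $H_B$ by the support of $h_B$ changes neither $\psi$ nor $f_\psi$, so any block state can be made minimal.

The right-hand side of \eqref{eq:fpsi} does not depend on $n$, and it is positive definite. It is $\K$-bi-invariant because $\psi$ is even, and multiplicative because $\F_k\ot\F_l\subset\F_{k+l}$. Hence $f_\psi$ is spherical.

Graphically, $f_\psi(g)$ is a sum over all ways of grouping the edges of the graph into bundles of parallel edges. A grouping induces a partition of the colors at each vertex. One places there the corresponding component of $\psi$ or $\bar\psi$, and contracts one index of $H_B$ along each bundle of colors $B$, using the sign rule.

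\begin{theo}\label{thm:main}
Let $D\geq2$.
\begin{enumerate}
\item The spherical functions of $(S_\infty^D,\mathrm{diag}\,S_\infty)$ are exactly the functions $f_\psi$, where $\psi$ is a minimal block state.
\item Two minimal block states $(H_B,\psi)$ and $(H'_B,\psi')$ have the same function if and only if there are grading-preserving unitaries $U_B:H_B\to H'_B$ such that $\psi'=\big(\bigoplus_\cP\bigotimes_{B\in\cP}U_B\big)\psi$.
\end{enumerate}
\end{theo}

\begin{ex}
For $D=2$, we have $V=(H_1\ot H_2)\oplus H_{12}$. The squared Schmidt coefficients of the first component of $\psi$ are the $\alpha_i$ in the even-even sector and the $\beta_j$ in the odd-odd sector. The second component carries the missing mass. We recover Thoma's theorem.
\end{ex}

\begin{ex}\label{ex:three}
For $D=3$, we have
\[
 V=(H_1\ot H_2\ot H_3)\oplus(H_1\ot H_{23})\oplus(H_2\ot H_{13})\oplus(H_3\ot H_{12})\oplus H_{123}\,.
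\]
Up to unitaries, each of the three middle components is determined by its marginal on $H_c$, and the last component by its norm. A spherical function of the tri-symmetric group is therefore given by an even vector $\varphi\in H_1\ot H_2\ot H_3$ and three positive grading-preserving operators $r_c$ on $H_c$, with
\[
 \|\varphi\|^2+\Tr r_1+\Tr r_2+\Tr r_3\leq1\,.
\]
The operator $h_{\{c\}}$ is the sum of $r_c$ and the marginal of $\varphi$ on $H_c$. When all three are injective, these data are unique up to grading-preserving local unitaries. The tensor product construction is the case $\|\varphi\|=1$.
\end{ex}

\begin{ex}
For $D\geq4$, several blocks of size at least two can occur together. A product of even vectors in $H_{12}\ot H_{34}$ gives the indicator function of $\{g_1=g_2,\ g_3=g_4\}$. This is the limit of a hypergraph-tensor state made of two large maximally entangled pairs. A general block state superposes such structures coherently.
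\end{ex}

\section{Dipole operators and their graphical equations}\label{sec:dip}

In this section we fix $f\in\cS_D$. Let $(\cH,\xi)$ be its Gelfand--Naimark--Segal (GNS) representation, so that $\xi$ is cyclic and $\K$-fixed, and $f(g)=\ip{\xi}{g\xi}$. We write $\omega(y)=\ip{\xi}{y\xi}$ for an operator $y$.

\subsection{Definition and first properties}

For a finite set $I\subset\N$, let $\cH_I$ be the space of vectors fixed by all elements of $\K$ that fix $I$ pointwise. We call a vector \emph{local} if it lies in some $\cH_I$. The vectors $g\xi$ are local, so local vectors are dense. We say that $n$ is \emph{fresh} for $v$ if $v\in\cH_I$ for some finite $I\not\ni n$. Every large $n$ is fresh for a given local vector.

If a block $b$ avoids replica $n$, let $t_{b,n}\in\G$ be the involution which exchanges each leg $(c,i)\in b$ with $(c,n)$. Suppose that $v,v'\in\cH_I$ and $b\subset[D]\times I$. Conjugating by a diagonal transposition shows that $\ip{v'}{t_{b,n}v}$ takes the same value for all $n\notin I$. This justifies the next definition.

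\begin{defi}
The \emph{dipole operator} $X_b$ is the weak limit of $t_{b,n}$ as $n\to\infty$. It is a self-adjoint contraction, and
\begin{equation}\label{eq:fresh}
 \ip{v'}{X_bv}=\ip{v'}{t_{b,n}v}\qquad\text{if $n$ is fresh for $v$ and $v'$, and $b$ avoids replica $n$.}
\end{equation}
We denote by $Z_b$ the projection onto $\ker X_b$, and by $\cA_b$ the von Neumann algebra generated by the $X_s$ with $\emptyset\neq s\subset b$.
\end{defi}

In a graph, $X_b$ inserts on the edges of $b$ a pair of new vertices, joined to each other by the remaining colors. For an ordinary state, it is the reduced density matrix of the parties in $\col(b)$.

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item For $g\in\G$, we have $gX_bg^{-1}=X_{gb}$. In particular, $g$ commutes with $\cA_b$ if it fixes the legs of $b$.
\item If $b$ and $b'$ are disjoint, then $\cA_b$ and $\cA_{b'}$ commute.
\item If $n$ is fresh for $v$, then it is fresh for $gv$ when $g$ fixes replica $n$. It is also fresh for $av$ when $a\in\cA_b$ and $b$ avoids replica $n$.
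\item If $n$ is fresh for $v$, then $X_{[D]_n}v=v$, and $Z_{W_n}v=Z_{(W^c)_n}v$ for $\emptyset\neq W\subsetneq[D]$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $n$ we have $gt_{b,n}g^{-1}=t_{gb,n}$, which gives 1. If $b$ and $b'$ are disjoint and $n$ is large, then $t_{b,n}$ fixes $b'$ and so commutes with $\cA_{b'}$. This gives 2. Point 3 follows from 1 by enlarging $I$.

For 4, take $m$ large. The diagonal transposition of $n$ and $m$ fixes $v$, and it equals both $t_{[D]_n,m}$ and $t_{W_n,m}\,t_{(W^c)_n,m}$. Hence $X_{[D]_n}v=v$ and $X_{W_n}v=X_{(W^c)_n}v$. The last two operators commute, so all their powers agree on $v$. Their spectral projections therefore agree on $v$ as well.
\end{proof}

By point 1, an element $a\in\cA_b$ has a well-defined copy $a_{b'}\in\cA_{b'}$ for every block $b'$ with the same colors. We call such a family of operators \emph{covariant}.

\subsection{Graphical equations from mirror doubling}

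To prove that a vector vanishes, we glue it to its mirror image. In the next lemma, the doubled graph contains a dipole placed next to the projection onto its own kernel.

\begin{lem}\label{lem:mirror}
Let $n$ be fresh for $v$, let $\emptyset\neq W\subset[D]$, and let $a\in\cA_{W_n}$. If $b_1,\dots,b_r$ are blocks with $(b_1\cup\dots\cup b_r)\cap[D]_n=W_n$, then
\begin{equation}
 X_{b_1}\cdots X_{b_r}\,a\,Z_{W_n}v=0\,.
\end{equation}
\end{lem}

\begin{proof}
If $W=[D]$, then $Z_{W_n}v=0$ by Lem.~\ref{lem:basic}. Assume $W\neq[D]$. By linearity and weak continuity we may take $a$ to be a product of dipole operators, and absorb it in $y=X_{b_1}\cdots X_{b_r}$. The operator $y$ commutes with $Z_{(W^c)_n}$. Using point 4 of Lem.~\ref{lem:basic} twice, we get
\[
 \|yZ_{W_n}v\|^2=\ip{v}{y^\dagger yZ_{(W^c)_n}v}=\ip{v}{y^\dagger yZ_{W_n}v}\,.
\]
By \eqref{eq:fresh}, we may replace the factors of $y^\dagger y$ one at a time by involutions $t_{b_j,m}$, using a new large index $m$ for each factor. The result is $\ip{v}{gZ_{W_n}v}$ for some $g\in\G$.

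This $g$ fixes the legs of $(W^c)_n$. It moves every leg of $W_n$ out of replica $n$: the first involution which touches such a leg sends it to a new replica, and no other involution touches that replica. Therefore $w=g^{-1}(W_n)$ is a block with colors $W$ which avoids replica $n$. We can write $g=g't_{w,n}$, where $g'$ fixes replica $n$.

Now $t_{w,n}Z_{W_n}=Z_wt_{w,n}$, and $n$ is fresh for both $v$ and $Z_wg'^{-1}v$. Applying \eqref{eq:fresh} in the opposite direction gives
\[
 \ip{v}{gZ_{W_n}v}=\ip{Z_wg'^{-1}v}{t_{w,n}v}=\ip{Z_wg'^{-1}v}{X_wv}=0\,.\qedhere
\]
\end{proof}

In the second equation, the kernel projection acts on legs which need not be fresh.

\begin{lem}\label{lem:second}
Let $n$ be fresh for $v$. Let $b=u\sqcup T_n$ be a block, where $T\neq\emptyset$ and $u$ is a block avoiding replica $n$. Then, for every $a\in\cA_{T_n}$,
\begin{equation}
 X_b\,a\,Z_uv=0\,.
\end{equation}
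\end{lem}

\begin{proof}
Set $C=\col(u)$ and $R=[D]\setminus(C\cup T)$, so that $C^c=T\cup R$. Let $v'$ be local, take $m$ large, and put $g=t_{b,m}$. By \eqref{eq:fresh} and Lem.~\ref{lem:basic},
\[
 \ip{v'}{X_baZ_uv}=\ip{v'}{Z_{C_m}a_{T_m}\,gv}=\ip{a_{T_m}^\dagger Z_{(C^c)_m}v'}{gv}\,.
\]
Since $v=X_{[D]_m}X_{[D]_n}v$, we have $gv=X_{b_1}X_{b_2}\,gv$, where
\[
 b_1=g([D]_m)=u\cup T_n\cup R_m\,,\qquad b_2=g([D]_n)=T_m\cup(T^c)_n\,.
\]
The legs of $b_1\cup b_2$ in replica $m$ are exactly those of $(C^c)_m$. Lem.~\ref{lem:mirror} thus gives $X_{b_2}X_{b_1}a_{T_m}^\dagger Z_{(C^c)_m}v'=0$, and the inner product vanishes. We conclude by density of the local vectors $v'$.
\end{proof}

\subsection{Decomposition into primitive blocks}

We now construct a projection $p_b$ expressing that the legs of $b$ are bound together, and that no proper subset of them stands on its own. The \emph{range projection} of an operator is the projection onto the closure of its range.

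\begin{defi}\label{def:p}
By induction on $|b|$, we set
\begin{equation}
 k_b=\prod_{\emptyset\neq s\subsetneq b}(1-p_s)\,,\qquad p_b=\text{range projection of }k_bX_b\,,\qquad d_b=\sum_{\cP\text{ partition of }b}\ \prod_{s\in\cP}p_s\,.
\end{equation}
For a single leg, $k_b=1$.
\end{defi}

The next proposition shows, within the same induction, that the factors in these products commute. Hence $k_b\geq p_b$ are covariant projections in $\cA_b$.

\begin{prop}\label{prop:blocks}
\leavevmode
\begin{enumerate}
\item If $n$ is fresh for $v$, and $b=u\sqcup T_n$ is as in Lem.~\ref{lem:second}, then $p_bv=0$.
\item If $b\neq b'$ and $b\cap b'\neq\emptyset$, then $p_bp_{b'}=0$. Consequently all the $p_b$ commute.
\item The operator $d_b$ is a projection, and $X_b(1-d_b)=0$. Equivalently, $1-d_b\leq Z_b$.
\end{enumerate}
In particular, $d_{[D]_i}\xi=\xi$ for every replica $i$.
\end{prop}

\begin{proof}
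We argue by induction on the size of the blocks. For single legs, 1 and 2 are empty statements and $d_b=p_b=1-Z_b$. Assume the three statements for all blocks smaller than $b$.

\smallskip
\emph{Point 1.} We must show that $X_bk_bv=0$. If $s\subsetneq b$ meets both $u$ and $T_n$, then $p_sv=0$ by induction. Therefore $k_bv=k'k''v$, where
\[
 k'=\prod_{\emptyset\neq s\subset T_n}(1-p_s)\in\cA_{T_n}\,,\qquad k''=\prod_{\emptyset\neq s\subset u}(1-p_s)\in\cA_u\,.
\]
We have $k''\leq1-d_u\leq Z_u$, and $n$ is fresh for $k''v$. By Lem.~\ref{lem:second}, $X_bk_bv=X_bk'Z_u(k''v)=0$.

\smallskip
\emph{Point 2.} Let $b'\neq b$ meet $b$, with $|b'|\leq|b|$. Then $s=b\cap b'$ is a non-empty proper subset of $b$. For $v$ local and $n$ large,
\[
 p_b\,t_{b',n}v=t_{b',n}\,p_{(b\setminus s)\cup\col(s)_n}\,v=0
\]
by point 1. Letting $n\to\infty$ gives $p_bX_{b'}=0$.

We conclude by a second induction, on $|b'|$. For $s'\subsetneq b'$, the projection $p_{s'}$ commutes with $p_b$, because either $s'$ is disjoint from $b$ or $p_bp_{s'}=0$. Thus $p_bk_{b'}X_{b'}=k_{b'}p_bX_{b'}=0$, which means that $p_bp_{b'}=0$.

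\smallskip
\emph{Point 3.} By point 2, the terms of $d_b$ are mutually orthogonal projections. Let $b=s\sqcup u$ with $s$ and $u$ non-empty. For $v$ local and $n$ large, Lem.~\ref{lem:second} gives
\[
 X_bZ_uk_s\,t_{s,n}v=t_{s,n}\,X_{u\cup\col(s)_n}\,k_{\col(s)_n}Z_uv=0\,.
\]
Hence $X_bZ_uk_sX_s=0$, that is, $X_bZ_up_s=0$. Point 2 also gives $p_sd_b=p_sd_u$. Since $1-d_u\leq Z_u$ by induction, we obtain
\[
 X_bp_s(1-d_b)=X_bZ_up_s(1-d_u)=0\,.
\]
The projection $1-k_b$ is the supremum of these commuting projections $p_s$, so $X_b(1-k_b)(1-d_b)=0$. On the other hand, $k_bd_b=p_b$, so $X_bk_b(1-d_b)=X_bk_b(1-p_b)$, which vanishes by the definition of $p_b$. Adding the two identities proves 3.

The last claim follows from point 3 and $X_{[D]_i}\xi=\xi$.
\end{proof}

\subsection{Integrality of the multiplicities}

From now on $f$ is spherical. Let $y$ and $y'$ belong to the von Neumann algebras generated by the permutations and dipole operators of two disjoint finite sets of replicas. Then
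\begin{equation}\label{eq:fact}
 \omega(yy')=\omega(y)\,\omega(y')\,.
\end{equation}
Indeed, for monomials this follows from \eqref{eq:fresh} and the multiplicativity of $f$. It extends to the general case by weak continuity in each variable.

Let $b_1,\dots,b_r$ be disjoint blocks with the same colors. We identify $\sigma\in S_r$ with the element of $\G$ which sends each $b_i$ to $b_{\sigma(i)}$ and fixes all other legs. For real $x\neq0$, we set
\[
 A^x_r=\sum_{\sigma\in S_r}\sgn(\sigma)\,\sigma\quad\text{if }x>0\,,\qquad A^x_r=\sum_{\sigma\in S_r}\sigma\quad\text{if }x<0\,.
\]
The following proposition adapts Okounkov's argument \cite{Ok} to blocks. It is analogous to the resolvent lemma of \cite[App.~A]{CCL}.

\begin{prop}\label{prop:int}
For each non-empty $B\subset[D]$, there are at most countably many distinct non-zero reals $x_j$, and positive integers $m_j$, with the following properties. For a block $b$ with colors $B$, let $e_{b,j}$ be the spectral projection of $X_b$ at $x_j$. Then $\sum_je_{b,j}=1-Z_b$. Moreover, for any $r=m_j+1$ disjoint blocks with colors $B$,
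\begin{equation}\label{eq:anti}
 A^{x_j}_r\,e_{b_1,j}\cdots e_{b_r,j}=0\,.
\end{equation}
\end{prop}

\begin{proof}
We first work with the blocks $B_1,B_2,\dots$ and the vector $\xi$. Write $X_i=X_{B_i}$, and let $\nu$ be the spectral measure of $X_1$ in the state $\omega$. For a Borel set $E$, put $e_i=1_E(X_i)$. Since $e_1e_2\,(1\,2)=e_1(1\,2)e_1$, Eqs.~\eqref{eq:fresh} and \eqref{eq:fact} give
\[
 \Big|\int_Ex\,d\nu(x)\Big|=\big|\omega\big(e_1e_2\,(1\,2)\big)\big|\leq\omega(e_1e_2)=\nu(E)^2\,.
\]
If $E\subset(\delta,1]$ or $E\subset[-1,-\delta)$, it follows that $\nu(E)=0$ or $\nu(E)\geq\delta$. So $\nu$ is purely atomic away from $0$. Let the $x_j$ be its non-zero atoms.

Take $E=\{x\}$ for one of these atoms, and set $\phi_r=\omega(A^x_r\,e_1\cdots e_r)$. This is non-negative, since $A_r^x/r!$ is a projection commuting with $e_1\cdots e_r$. With $P=e_1\cdots e_{r-1}$, we have
\[
 A^x_r=A^x_{r-1}\Big(1-\sgn(x)\sum_{i<r}(i\,r)\Big)\,,\qquad(i\,r)\,Pe_r=P\,(i\,r)\,P\,.
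\]
By \eqref{eq:fresh}, $\omega(A^x_{r-1}P(i\,r)P)=\omega(A^x_{r-1}PX_iP)=x\phi_{r-1}$. Together with \eqref{eq:fact}, this yields
\[
 \phi_r=\phi_{r-1}\big(\nu(\{x\})-(r-1)|x|\big)\,,\qquad\phi_1=\nu(\{x\})\,.
\]
Non-negativity for all $r$ forces $m=\nu(\{x\})/|x|$ to be an integer. Then $\phi_{m+1}=0$, so $A^x_{m+1}e_1\cdots e_{m+1}\xi=0$.

It remains to pass from $\xi$ to all of $\cH$. Let $y(b_1,\dots,b_r)$ be a family of operators, indexed by disjoint blocks with colors $B$, such that $g\,y(b_1,\dots,b_r)\,g^{-1}=y(gb_1,\dots,gb_r)$ for all $g\in\G$. Suppose that $y(B_1,\dots,B_r)\xi=0$. For $h\in\G$ and distinct large $n_1,\dots,n_r$, put $t=\prod_it_{b_i,n_i}$. Then
\[
 y(b_1,\dots,b_r)\,t\,h\xi=t\,h\,y(B_{n_1},\dots,B_{n_r})\,\xi=0\,.
\]
Taking successive weak limits and using cyclicity, we get $y(b_1,\dots,b_r)X_{b_1}\cdots X_{b_r}=0$.

Apply this first to the spectral projection of $X_b$ on the complement of $\{0,x_1,x_2,\dots\}$. That projection vanishes, so $\sum_je_{b,j}=1-Z_b$. Apply it next to the left-hand side of \eqref{eq:anti}, on which $X_{b_1}\cdots X_{b_r}$ acts as the non-zero scalar $x_j^r$. This proves \eqref{eq:anti}.
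\end{proof}

\begin{cor}\label{cor:types}
There is an orthogonal decomposition $p_b=\sum_jp_{b,j}$ into covariant projections of $\cA_b$ with the following property. For any disjoint blocks $b_1,\dots,b_r$ with colors $B$, the representation of $S_r$ on the range of $p_{b_1,j}\cdots p_{b_r,j}$ contains only Young diagrams with at most $m_j$ rows if $x_j>0$, and only Young diagrams with at most $m_j$ columns if $x_j<0$.
\end{cor}

\begin{proof}
Let $q_0=0$, and let $q_j$ be the range projection of $k_b(e_{b,1}+\dots+e_{b,j})$. These projections increase to $p_b$. The difference $p_{b,j}=q_j-q_{j-1}$ is the range projection of $(1-q_{j-1})k_be_{b,j}$. Polar decomposition gives a covariant partial isometry $\eta_b\in\cA_b$ with $\eta_b\eta_b^\dagger=p_{b,j}$ and $\eta_b^\dagger\eta_b\leq e_{b,j}$.

The product $\eta_{b_1}\cdots\eta_{b_r}$ commutes with $S_r$. Hence \eqref{eq:anti} remains true with $p$ in place of $e$. Finally, a diagram with more than $m_j$ rows contains the sign representation when restricted to $S_{m_j+1}$, and a diagram with more than $m_j$ columns contains the trivial one.
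\end{proof}

\section{Classification of spherical functions}\label{sec:class}

\subsection{Reconstruction of a block state}

\begin{proof}[Proof of Thm.~\ref{thm:main}, point 1]
We have seen that each $f_\psi$ is spherical. Conversely, let $f$ be spherical, and keep the notations of Sec.~\ref{sec:dip}. Call \emph{type} a pair $\tau=(B,j)$ as in Prop.~\ref{prop:int}, and write $x_\tau$ and $m_\tau$ for the corresponding numbers. Let $H_\tau=\C^{m_\tau}$, declared even if $x_\tau>0$ and odd if $x_\tau<0$. We set $H_B=\bigoplus_jH_{(B,j)}$.

\medskip
\emph{Embedding $n$ replicas in $\F_n$.} A \emph{configuration} $\kappa$ is a partition of $[D]\times[n]$ into blocks, together with a type $\tau(b)=(\col(b),j(b))$ for each block. We set
\[
 Q_\kappa=\prod_{b\in\kappa}p_{b,j(b)}\,,\qquad\F_\kappa=\bigotimes_{b\in\kappa}H_{\tau(b)}\,.
\]
Then $\F_n=\bigoplus_\kappa\F_\kappa$. By Prop.~\ref{prop:blocks}, the $Q_\kappa$ are mutually orthogonal projections. For $g\in\G_n$, we have $gQ_\kappa g^{-1}=Q_{g\kappa}$ and $g\F_\kappa=\F_{g\kappa}$.

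The legs of a block have distinct colors. The stabilizer of $\kappa$ in $\G_n$ is therefore $\prod_\tau S_{n_\tau}$, where $S_{n_\tau}$ permutes the $n_\tau$ blocks of type $\tau$. It acts on $\F_\kappa$ as the outer tensor product of the representations $(\C^{m_\tau})^{\ot n_\tau}$, twisted by the sign for odd types. By Cor.~\ref{cor:types} and Schur--Weyl duality, every irreducible representation of the stabilizer which occurs in $Q_\kappa\cH$ also occurs in $\F_\kappa$.

We can thus choose, for one $\kappa$ in each $\G_n$-orbit, an isometry $J_\kappa:Q_\kappa\cH\to\F_\kappa\ot\ell^2$ intertwining the stabilizer. We extend this choice to the orbit by $J_{g\kappa}=(g\ot1)J_\kappa g^{-1}$. The result is a $\G_n$-equivariant isometry
\[
 J:\bigoplus_\kappa Q_\kappa\cH\longrightarrow\F_n\ot\ell^2\,.
\]

By the last claim of Prop.~\ref{prop:blocks}, $\xi=\sum_\kappa Q_\kappa\xi$, where the sum runs only over configurations in which each block lies inside one replica. The unit vector $\Xi_n=J\xi$ therefore belongs to $V^{\ot n}\ot\ell^2$. It is invariant under the diagonal $S_n$, and
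\begin{equation}\label{eq:Xi}
 f(g)=\ip{\Xi_n}{(g\ot1)\,\Xi_n}\,,\qquad g\in\G_n\,.
\end{equation}

\medskip
\emph{Parity.} Write $V=\bigoplus_\theta\F_\theta$, where $\theta$ runs over the configurations of one replica. Each $\F_\theta$ is finite-dimensional and has a definite parity. In the state $\Xi_n$, a given replica lies in $\F_\theta$ with probability $\pi(\theta)=\|Q_\theta\xi\|^2$. This probability does not depend on $n$, and $\sum_\theta\pi(\theta)=1$.

If $\F_\theta$ is odd, the sign rule makes $\Xi_n$ antisymmetric in the replicas which lie in $\F_\theta$. There are then at most $\dim\F_\theta$ of them, so $n\pi(\theta)\leq\dim\F_\theta$ for all $n$. Hence $\pi(\theta)=0$. Denoting by $E$ the even part of $V$, we conclude that $\Xi_n\in\Sym^n(E)\ot\ell^2$.

\medskip
\emph{The limit $n\to\infty$.} Let $\Gamma_n^{(k)}$ be the marginal of $\Xi_n$ on the first $k$ replicas. For a finite set $F$ of configurations $\theta$, let $\Pi_F$ be the finite-rank projection onto $\bigoplus_{\theta\in F}\F_\theta$. We have
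\[
 \Tr\big(\Gamma_n^{(k)}(1-\Pi_F^{\ot k})\big)\leq k\sum_{\theta\notin F}\pi(\theta)\,,
\]
uniformly in $n$. The sequence $(\Gamma_n^{(k)})_{n\geq k}$ is therefore relatively compact in trace norm. Along a diagonal subsequence it converges, for each $k$, to a density operator $\Gamma^{(k)}$ on $\Sym^k(E)$. These limits are compatible under partial trace. Let $\mu$ be the measure given by the de Finetti theorem.

For $g\in\G_k$, let $C_g$ be the compression of $g$ to $E^{\ot k}\subset\F_k$. For $n\geq k$, the element $g$ acts as $g\ot1$ on $\F_k\ot E^{\ot(n-k)}$. So \eqref{eq:Xi} reads $f(g)=\Tr(\Gamma_n^{(k)}C_g)$, and in the limit
\[
 f(g)=\int f_\psi(g)\,d\mu(\psi)\,,\qquad g\in\G\,.
\]
By Lem.~\ref{lem:mult}, $f=f_\psi$ for $\mu$-almost every $\psi$. We choose one such $\psi$ and make it minimal.
\end{proof}

\subsection{Local unitary classification of block states}

Given a block state $\psi$, we embed $\F_n$ in $\F_{n+1}$ by $v\mapsto v\ot\psi$, and denote by $\F_\infty$ the completed union. This is a unitary representation of $\G$, in which $\xi=\psi^{\ot\infty}$ generates the GNS representation of $f_\psi$. The weak limits $X_b$ exist on $\F_\infty$, and we define $p_b$ there by the recursion of Def.~\ref{def:p}. These operators can be computed explicitly.

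\begin{lem}\label{lem:model}
Let $b\subset L=[D]\times[n]$ be a block with colors $B$. On $\F_n$, the operator $X_b$ equals $\Theta\rho_B\ot1$ on the subspace $V_B\ot\F(L\setminus b)$ where $b$ is a union of blocks, and it vanishes on the orthogonal complement. If $\psi$ is minimal, then $p_b$ is the projection onto $H_B\ot\F(L\setminus b)$, and $p_bX_bp_b$ equals $\Theta h_B\ot1$ on that subspace.
\end{lem}

\begin{proof}
For $v,v'\in\F_n$, we have $\ip{v'}{X_bv}=\ip{v'\ot\psi}{t_{b,n+1}(v\ot\psi)}$. Replica $n+1$ is a union of blocks after the exchange if and only if $b\cup(B^c)_{n+1}$ is a union of blocks before it. So the only contributions come from the component of $v$ in $V_B\ot\F(L\setminus b)$ and the component of $\psi$ in $V_B\ot V_{B^c}$.

Write the latter in Schmidt form as $\sum_i\sqrt{\lambda_i}\,a_i\ot a_i'$, with vectors of definite parity. Let $z\in V_B$ have definite parity. The exchange sends $z\ot a_i\ot a_i'$ to $\pm\,a_i\ot z\ot a_i'$, with a minus sign when $z$ and $a_i$ are both odd. Contracting the last two factors with $\psi$ gives $\sum_i\lambda_i\ip{a_i}{z}\,\Theta a_i=\Theta\rho_Bz$.

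For the second claim we use induction on $|b|$. By the induction hypothesis, $k_b$ acts on $V_B\ot\F(L\setminus b)$ as the projection $\Pi$ of $V_B$ onto $H_B$. The range of $\Pi\Theta\rho_B$ has the same closure as the range of $\Pi\rho_B\Pi=h_B$. By minimality, this closure is $H_B$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}, point 2]
The unitaries $U_B$ induce a $\G_n$-equivariant unitary between the spaces $\F_n$, so the condition is sufficient.

Conversely, let $\psi$ be minimal. Decompose $H_B=\bigoplus_{x\neq0}H_{B,x}$ into eigenspaces of the injective trace-class operator $\Theta h_B$. Each $H_{B,x}$ is finite-dimensional, and it is even or odd according to the sign of $x$. By Lem.~\ref{lem:model}, the projection $q_{b,x}$ onto the subspace where $b$ is a block lying in $H_{B,x}$ is a spectral projection of $p_bX_bp_b$.

Thus $q_{b,x}$ is obtained from the group representation by weak limits, algebraic operations, range projections and spectral projections. All of these commute with restriction to the cyclic subspace generated by $\xi$. It follows that $f_\psi$ determines the expectation in $\xi$ of any product of group elements and projections $q_{b,x}$. In particular, it determines
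\[
 \ip{\xi}{q_{B_1,x}\,\xi}=|x|\dim H_{B,x}\,.
\]

Now suppose that $f_\psi=f_{\psi'}$. By the last formula, we may identify $H'_{B,x}$ with $H_{B,x}$ for all $B$ and $x$. Define configurations $\kappa$, subspaces $\F_\kappa$ and projections $Q_\kappa$ as in the previous proof, now using the types $(B,x)$ and the projections $q_{b,x}$. Then
\begin{equation}\label{eq:same}
 \ip{\psi^{\ot n}}{gQ_\kappa\psi^{\ot n}}=\ip{\psi'^{\ot n}}{gQ_\kappa\psi'^{\ot n}}\qquad\text{for all $n$, $\kappa$ and $g\in\G_n$}\,.
\end{equation}

The compact group $\cU=\prod_{B,x}U(H_{B,x})$ acts continuously on $\F_n$ and preserves each $\F_\kappa$. Looking at its center, we see that there is no non-zero $\cU$-intertwiner $\F_\kappa\to\F_{\kappa'}$ unless $\kappa$ and $\kappa'$ have the same number of blocks of each type. In that case, Schur--Weyl duality shows that the intertwiners are spanned by the operators $gQ_\kappa$ with $g\kappa=\kappa'$.

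Consider the averages over $\cU$ of the projections onto $\psi^{\ot n}$ and $\psi'^{\ot n}$. Their matrix blocks between the spaces $\F_\kappa$ are intertwiners, and by \eqref{eq:same} they have the same trace against every intertwiner. The two averages are therefore equal. Evaluating them on $\psi'^{\ot n}$ gives
\[
 \int_\cU|\ip{\psi'}{U\psi}|^{2n}\,dU=\int_\cU|\ip{\psi'}{U\psi'}|^{2n}\,dU\,.
\]
Take $2n$-th roots and let $n\to\infty$. Haar measure has full support, so $\max_U|\ip{\psi'}{U\psi}|=1$. Hence $\psi'=e^{i\vartheta}U\psi$ for some $U\in\cU$ and some real $\vartheta$. The phase is absorbed by multiplying each $U_B$ by $e^{i\vartheta|B|/D}$.
\end{proof}

\section{Limits of multipartite states and of Kronecker coefficients}\label{sec:app}

\subsection{Multipartite states of growing dimension}

We call $\psi$ a \emph{tensor state} if $H_B=0$ whenever $|B|\geq2$. Purely even tensor states are ordinary $D$-partite pure states, and for them $f_\psi$ is the function \eqref{eq:trace}.

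\begin{cor}\label{cor:limits}
\leavevmode
\begin{enumerate}
\item Every spherical function is a pointwise limit of functions of finite-dimensional tensor states.
\item A function on $\G$ is a pointwise limit of trace-invariants of ordinary finite-dimensional pure states if and only if it equals $f_\psi$ for a minimal block state whose spaces $H_B$ are all purely even.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\psi$ be a block state. We attach to each block a GHZ state of dimension $N$. For $B=\{c\}$, set $L_{c,B}=H_B$. For $|B|\geq2$, set $L_{c,B}=H_B\ot\C^N$ if $c=\min B$, and $L_{c,B}=\C^N$ for the other $c\in B$, with $\C^N$ even. Put $L_c=\bigoplus_{B\ni c}L_{c,B}$. We embed $H_B$ in $\bigotimes_{c\in B}L_{c,B}$ by the identity if $|B|=1$, and otherwise by
\[
 z\longmapsto z\ot N^{-1/2}\sum_{i=1}^N|i\rangle^{\ot|B|}\,.
\]
Applying these maps to every block defines a $\G_n$-equivariant map $I_N:\F_n\to(L_1\ot\dots\ot L_D)^{\ot n}$. It is isometric on the summand of each partition.

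Consider two different partitions. If some leg belongs to blocks with different sets of colors in the two partitions, the images of the summands are orthogonal. Otherwise, for some $B$ with $|B|\geq2$, the two partitions group the same legs differently into blocks of colors $B$. The overlap of the corresponding products of GHZ states is then at most $1/N$. Hence $I_N^\dagger I_N=1+O(1/N)$ in operator norm for fixed $n$, and $I_N$ is an isometry for $n=1$.

The vector $\psi_N=I_N\psi$ is thus a tensor state, with $\psi_N^{\ot n}=I_N\psi^{\ot n}$. We obtain $f_{\psi_N}(g)=f_\psi(g)+O(1/N)$ for each $g$. Since $f_\varphi(g)$ is continuous in $\varphi$, we may further truncate to finite dimensions. This proves 1. It also proves the ``if'' part of 2, because $\psi_N$ is ordinary when all the $H_B$ are even.

Conversely, a pointwise limit $f$ of trace-invariants lies in $\cS_D$ and is multiplicative. So $f=f_\psi$ with $\psi$ minimal. For ordinary states, $X_b\geq0$ by Lem.~\ref{lem:model}. This property passes to the limit: for $v=\sum_ic_ig_i\xi$, Eq.~\eqref{eq:fresh} expresses $\ip{v}{X_bv}$ as a fixed finite linear combination of values of $f$. Hence $|x|\dim H_{B,x}=\ip{\xi}{q_{B_1,x}\xi}=0$ for every $x<0$, and all the $H_B$ are even.
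\end{proof}

Trace-invariants are bounded by $1$, so every sequence of $D$-partite pure states has a subsequence along which they all converge. Purely even minimal block states, up to local unitaries, therefore form the compactification of the space of local unitary orbits by trace-invariants.

\subsection{Kronecker coefficients}

A sequence of Young diagrams $\lambda$ with $|\lambda|\to\infty$ has \emph{frequencies} $(\alpha,\beta)$ if, for each $i$, the lengths of the $i$-th row and $i$-th column divided by $|\lambda|$ tend to $\alpha_i$ and $\beta_i$. We use two results of Vershik and Kerov \cite{VK}.
\begin{itemize}
\item Along such a sequence, the normalized characters $\chi^\lambda/\dim\lambda$ converge pointwise to $\chi_{\alpha,\beta}$.
\item Write the restriction of $\chi_{\alpha,\beta}$ to $S_n$ as $\sum_\lambda M_n(\lambda)\,\chi^\lambda/\dim\lambda$. Under the probability measures $M_n$, the normalized row and column lengths converge in probability to $\alpha$ and $\beta$.
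\end{itemize}

We call a $D$-tuple of diagrams of size $n$ \emph{admissible} if the tensor product of the corresponding representations of $S_n$ has a non-zero invariant vector. For $D=3$, this means that the Kronecker coefficient is non-zero.

\begin{cor}\label{cor:kron}
Let $(\alpha^c,\beta^c)_{c\in[D]}$ be Thoma parameters as in \eqref{eq:thoma}. The following are equivalent.
\begin{enumerate}
\item They are the frequencies of a sequence of admissible tuples.
\item There is a block state such that, for each $c$, the non-zero eigenvalues of $h_{\{c\}}$ on the even and odd parts of $H_{\{c\}}$ are the non-zero terms of $\alpha^c$ and $\beta^c$ respectively.
\end{enumerate}
For $D=3$, the operators $h_{\{c\}}$ are those of Ex.~\ref{ex:three}.
\end{cor}

\begin{proof}
By \eqref{eq:fresh} and Lem.~\ref{lem:model}, the value of $f_\psi$ on a $k$-cycle of color $c$ is $\Tr\big(h_{\{c\}}(\Theta h_{\{c\}})^{k-1}\big)$ for $k\geq2$. Thus the restriction of $f_\psi$ to the $c$-th factor of $\G$ is the Thoma character whose parameters are the even and odd spectra of $h_{\{c\}}$. Recall that a Thoma character determines its parameters \cite{Thoma}.

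Assume 1. Choose an invariant unit vector $v$ for each tuple, and consider the function $g\mapsto\ip{v}{gv}$ on $\G_n$. By Schur's lemma, its restriction to the $c$-th factor is the normalized character of the $c$-th diagram. A subsequence converges pointwise to some $f\in\cS_D$, whose restriction to the $c$-th factor is $\chi_{\alpha^c,\beta^c}$. By Lem.~\ref{lem:mult} and Thm.~\ref{thm:main}, $f$ is an average of functions $f_\psi$. The characters $\chi_{\alpha^c,\beta^c}$ are multiplicative, so the variance identity \eqref{eq:var} applies to every $g$ in a single factor. Almost every $f_\psi$ in the average therefore has the same $D$ restrictions as $f$. This gives 2.

Assume 2. Decompose $\psi^{\ot n}$ into isotypic components under $\G_n$. Each component is invariant under the diagonal $S_n$, so their squared norms define a probability measure on admissible tuples. Its $c$-th marginal is the measure $M_n$ of $\chi_{\alpha^c,\beta^c}$. All $D$ marginals concentrate, so a union bound and a diagonal argument produce the required sequence.
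\end{proof}

\section{Outlook on admissible representations}

For $D=2$, Olshanski and Okounkov went beyond spherical representations \cite{Ol,Ok}. They classified the irreducible representations in which local vectors are dense, without requiring a $\K$-fixed vector. We have not treated this problem for $D\geq3$. The dipole operators, Lems.~\ref{lem:mirror} and \ref{lem:second}, and points 1--3 of Prop.~\ref{prop:blocks} use only the density of local vectors, so they remain available in that setting. What is missing is a description of the finitely many legs which may then lie outside every primitive block.

\appendix

\section{Proof of Lem.~\ref{lem:mult}}\label{app}

The set $\cS_D$ is convex, compact and metrizable for pointwise convergence. By Choquet's theorem, each of its elements is an average of extreme points.

Let $f$ be extreme, with GNS representation $(\cH,\xi)$. A projection $P$ commuting with $\G$ splits $f$ into two positive definite bi-invariant functions. Extremality gives $\ip{\xi}{Pg\xi}=\lambda f(g)$ for some constant $\lambda$, and so $P=\lambda$ by cyclicity. The representation is therefore irreducible.

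Given $h\in\G$, let $h^{(j)}$ be $\K$-conjugates of $h$ whose supports go to infinity. Their matrix elements between vectors $g\xi$ are eventually constant, so they converge weakly. The limit commutes with $\G$, and is thus the scalar $f(h)$. If $g$ and $h$ have disjoint supports, then $f(gh)=f(gh^{(j)})$ for large $j$. Hence $f(gh)=f(g)f(h)$, and $f$ is multiplicative.

Finally, let $f=\int f'\,d\mu(f')$ be an average of multiplicative functions in $\cS_D$. Given $g$, let $\tilde g$ be a $\K$-conjugate of $g^{-1}$ whose support is disjoint from that of $g$. Then $f'(g\tilde g)=|f'(g)|^2$, so
\begin{equation}\label{eq:var}
 \int|f'(g)-f(g)|^2\,d\mu(f')=f(g\tilde g)-|f(g)|^2\,.
\end{equation}
If $f$ is multiplicative, the right-hand side vanishes for every $g$. Since $\G$ is countable, $f'=f$ almost surely. Applying this to a Choquet decomposition shows that a multiplicative $f$ is extreme. \qed

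\end{document}
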